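\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sh}{\mathsf h}
\newcommand{\eps}{\epsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Exact mass ratios for affine Toda fields at weak coupling}
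\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the particle masses, up to a common factor, of the $A_r$ affine Toda field theories on the plane, defined by their path integral at small real coupling.
There are $r$ isolated mass shells, and their masses are exactly proportional to $\sin(\pi a/(r+1))$, as predicted by Arinshtein, Fateev and Zamolodchikov in 1979.
For $E_8$ there are three particles below the two-particle threshold, with mass ratios exactly $1:2\cos\frac\pi5:2\cos\frac\pi{30}$.
The proof combines convexity estimates, a probabilistic construction of a higher-spin conserved current, and a derivation of the bootstrap equation for its charge.
\end{abstract}

\section{Introduction}
\subsection{Model and main results}

Affine Toda models are the vector valued relatives of the sinh-Gordon model.
Let $\alpha_1,\dots,\alpha_r\in\R^r$ be simple roots of type $A_r$ or $E_8$ with $|\alpha_i|^2=2$, and let $\alpha_0$ be the lowest root.
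There are positive integers $n_i$ with $n_0=1$ and $\sum_{i=0}^rn_i\alpha_i=0$.
The model is the formal measure on fields $\phi\colon\R^2\to\R^r$ given by
\begin{equation}\label{eq:formal}
d\nu(\phi)\propto\exp\Big[-\int_{\R^2}\Big(\frac12|\nabla\phi|^2+\frac1\beta\sum_{i=0}^rn_ie^{\sqrt\beta\,\alpha_i\cdot\phi}\Big)dx\Big]d\phi .
\end{equation}
There is no mass term, and the prefactor $1/\beta$ only fixes the unit of length.
Type $A_1$ is the massless sinh-Gordon model.

We write $\gamma=\sqrt\beta$ and regularise on a lattice, as in \cite{Hof}.
For $\eps\in2^{-\mathbb N}$, let $\Lambda$ be either a rectangular torus of mesh $\eps$ with integer sides, or a disc in $\eps\Z^2$ centred at $0$ with zero boundary values.
Let $c_\eps=\frac1{2\pi}\log\frac1\eps+O(1)$ be the diagonal value at $0$ of the lattice Green function of the unit disc. Set
\begin{equation}
M_i=e^{\gamma\alpha_i\cdot\phi-\gamma^2c_\eps},\qquad V=\gamma^{-2}\sum_in_iM_i,\qquad
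d\nu_{\eps,\Lambda}\propto e^{-S}d\phi,\qquad S=\int_\Lambda\Big(\frac12|\nabla\phi|^2+V\Big),
\end{equation}
where $\int_\Lambda=\eps^2\sum_\Lambda$.

The \emph{classical masses} $\bar m_a$ are the eigenvalues of $\bar m=(\sum_in_i\alpha_i\alpha_i^T)^{1/2}$.
Let $e_a\in\C^r$ be orthonormal eigenvectors, and define $\bar a$ by $e_{\bar a}=\overline{e_a}$.
\begin{itemize}
\item For $A_r$ let $\sh=r+1$. We identify $\R^r$ with $\{\phi\in\R^{\sh}\colon\sum_j\phi^j=0\}$, so that $\alpha_j\cdot\phi=\phi^j-\phi^{j+1}$ with indices modulo $\sh$.
Then $e_a=\sh^{-1/2}(e^{2\pi ija/\sh})_j$ and $\bar m_a=2\sin(\pi a/\sh)$.
The cyclic shift of coordinates is a symmetry, under which $e_a\cdot\phi$ has charge $\sigma_a=a\in\Z_{\sh}$.
\item For $E_8$ the $e_a$ are real and we give every observable the charge $0$.
The masses $\bar m_1<\dots<\bar m_8$ satisfy $\bar m_2=2\bar m_1\cos\frac\pi5$, $\bar m_3=2\bar m_1\cos\frac\pi{30}$ and $\bar m_4>2\bar m_1$, see \cite{BCDS}.
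\end{itemize}
The multi-particle threshold for the charge $\sigma$ is
\[
\bar\mu_\sigma=\min\{\bar m_{a_1}+\dots+\bar m_{a_n}\colon n\ge2,\ \sigma_{a_1}+\dots+\sigma_{a_n}=\sigma\}.
\]
We call $a$ \emph{light} if $\bar m_a<\bar\mu_{\sigma_a}$.
For $A_r$ every $a$ is light. For $E_8$ the light indices are $1,2,3$.

A Euclidean invariant, reflection positive measure determines a Hilbert space $\cH=\bigoplus_\sigma\cH_\sigma$ with vacuum $\Omega$ and a positive energy representation of the Poincar\'e group \cite{KL}.
We denote by $H$, $P$ and $\mathsf M=(H^2-P^2)^{1/2}$ the energy, momentum and mass operators.
Our main result is part (iii) of the following theorem. The first two parts give it a meaning.

\begin{theorem}\label{thm:main}
Consider type $A_r$ with $r\ge1$, or type $E_8$. For every small $\delta>0$ there is $\beta_0>0$ such that the following holds for all $\beta\in(0,\beta_0)$.
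\begin{enumerate}
\item[(i)] As $\eps\to0$ and $\Lambda\uparrow\R^2$, the measures $\nu_{\eps,\Lambda}$ converge, in the sense of finite dimensional distributions, to a measure $\nu$. It is Euclidean invariant, reflection positive and exponentially clustering.
\item[(ii)] The spectrum of $\mathsf M$ on $\cH_\sigma\cap\Omega^\perp$ below $\bar\mu_\sigma-\delta$ consists of one eigenvalue $m_a$ for each light $a$ of charge $\sigma$. Each eigenspace is irreducible, and $m_a\to\bar m_a$ as $\beta\to0$.
\item[(iii)] The ratios of these masses do not depend on $\beta$. They are
\begin{align}
\frac{m_a}{m_1}&=\frac{\sin(\pi a/(r+1))}{\sin(\pi/(r+1))},\quad 1\le a\le r,&&\text{for }A_r,\label{eq:A}\\
\frac{m_2}{m_1}&=\frac{1+\sqrt5}2,\qquad\frac{m_3}{m_1}=2\cos\frac\pi{30},&&\text{for }E_8.\label{eq:E}
\end{align}
\end{enumerate}
\end{theorem}

Let $\phi_a=e_a\cdot(\phi-\E_\nu\phi)$. In probabilistic terms, the theorem gives exact ratios of correlation lengths.

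\begin{corollary}\label{cor:main}
For $A_r$ and small $\beta$ there are $m,\eta,Z_a>0$ such that, as $|x|\to\infty$,
\[
\E_\nu\big[\phi_a(x)\overline{\phi_a(0)}\big]=Z_aK_0\Big(m|x|\sin\frac{\pi a}{r+1}\Big)\big(1+O(e^{-\eta|x|})\big),\qquad1\le a\le r,
\]
where $K_0$ is the modified Bessel function.
\end{corollary}

\begin{remark}
The identities \eqref{eq:A} and \eqref{eq:E} hold at fixed $\beta>0$, with no error term.
We make no assumption on the scattering matrix or on asymptotic completeness.
\end{remark}

\begin{remark}
The same ratios are expected at larger coupling and for the other simply laced types.
We do not prove this.
We also do not treat the five $E_8$ masses above the threshold, and we do not compute $m_1$ as a function of $\beta$.
\end{remark}

\subsection{Literature}

Exponential interactions with a mass term go back to \cite{HK}.
Our starting point is the work of Hofstetter \cite{Hof}, who compares the Liouville and sinh-Gordon fields with the free field by means of convexity and the Brascamp--Lieb inequality, and who singles out the removal of the mass term as an open problem.
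For the massless sinh-Gordon model, the cylinder and the free energy are studied in \cite{GGV,BOW} and the hierarchical version in \cite{ABHZ}.
Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} construct it on the plane and prove a mass gap in the whole $L^2$ phase.
Their argument rests on correlation inequalities for scalar fields. It does not address the particle spectrum.

The spectrum \eqref{eq:A} is part of the exact solution proposed in \cite{AFZ}.
The proposal was extended to all simply laced types in \cite{BCDS,CM,Dor}.
In that literature the survival of the classical ratios is a hypothesis, supported by loop computations and by the consistency of the bootstrap, see \cite{Cor}.
The idea that a conserved charge and a cubic coupling force an algebraic relation between masses is also taken from physics.
Our derivation of the golden ratio from this relation follows Zamolodchikov \cite{Zam}.
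Conserved currents were obtained algebraically by Feigin and Frenkel \cite{FF}, whose theorem we use for $E_8$.
For the conformal $A_2$ Toda theory, a higher-spin Ward identity is proved probabilistically in \cite{CH}.
Integrable models have also been constructed from a prescribed scattering matrix \cite{Lec}, in which case the masses are an input.
We are not aware of an earlier proof of \eqref{eq:A} or \eqref{eq:E} for the measure \eqref{eq:formal}.

Isolated mass shells at weak coupling were first obtained for $P(\phi)_2$, by cluster expansion \cite{GJS}.
We use instead the Helffer--Sj\"ostrand formula \cite{HS}, which was applied to correlation asymptotics on the lattice in \cite{Sjo}, and was combined with bounds uniform in the initial data in \cite{DG}.
The complex analysis in Section~\ref{sec:boot} is close to Fredenhagen's proof of the cluster theorem \cite{Fre}.

\subsection{Notation}

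We write $x=(x_0,x_1)=x_0+ix_1$, call $x_0$ the time, and let $\partial,\bar\partial$ be the complex derivatives.
The dot product is bilinear.
$B_t(x)$ is the open disc, $B_t=B_t(0)$, and $G_t$ is the Dirichlet Green function of $B_t$.
$DF$ is the $L^2$ gradient of an observable $F$ with respect to the field, and $\|F\|_p$ is its $L^p$ norm.
We put $V'=\gamma^{-1}\sum n_i\alpha_iM_i$ and $V''=\sum n_i\alpha_i\alpha_i^TM_i$.

Fix a smooth radial probability density $\chi$ supported in $B_1$, and let $\chi_\rho=\rho^{-2}\chi(\cdot/\rho)$.
Set $\phi_\rho=\chi_\rho*\phi$, $c_\rho=\avg{\chi_\rho,G_1\chi_\rho}$ and $M_{i,\rho}=\exp(\gamma\alpha_i\cdot\phi_\rho-\gamma^2c_\rho)$.
In the continuum, $M_i=\lim_{\rho\to0}M_{i,\rho}$ is the Gaussian multiplicative chaos.
$\cF_t$ is the $\sigma$-algebra of the field outside $B_t$.
$\E^0_t$ is the expectation in which the field in $B_t$ is replaced by $h+X$, where $h$ is its harmonic extension and $X$ is an independent free field with covariance $G_t$.

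Constants do not depend on $\gamma$ unless this is indicated.
We write $F=O(t^{k-})$ if for all $p<\infty$ and $\eta>0$ there are $C,\gamma_0$ such that $\|F\|_p\le Ct^{k-\eta}$ for $t\le1$ and $\gamma\le\gamma_0$.
Only finitely many $p$ and $\eta$ will be used.

\section{Particles, charges and the bootstrap equation}

This section states the four propositions from which Theorem~\ref{thm:main} is deduced. Throughout, $\gamma$ is small.

\subsection{The measure and its one-particle states}

\begin{proposition}\label{prop:measure}
Theorem~\ref{thm:main}(i) holds.
For $t\le1$ we have $\E[F\mid\cF_t]=\E^0_t[Fe^{-V(B_t)}]/\E^0_t[e^{-V(B_t)}]$.
For smooth cylinder functions $F$, test functions $g$, and $f$ supported in $B_1$,
\begin{gather}
\E\big[(\phi(-\Delta g)+V'(g))F\big]=\E[DF(g)],\label{eq:DS}\\
\var F\le C\,\E\|DF\|_{H^{-1}}^2,\label{eq:P}\\
\E e^{\gamma\phi(f)}\le\exp\big(C\|f\|_{L^1}+\tfrac12\gamma^2\avg{f,G_4f}\big).\label{eq:exp}
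\end{gather}
\end{proposition}

Currents are not random distributions, so we represent them by observables in small discs.
Fix a large $p$, to be chosen in Section~\ref{sec:boot}.
A \emph{local field} $A$ is a family $(A^t)_{0<t\le1}$ such that $A^t$ depends on the field in $\bar B_t$, $\|A^t\|_p\le Ct^{-N}$, and $\E[A^{t'}\mid\cF_t]$ is the same for all $t'\le t$.
Let $A^t(x)$ be the translate.
The correlation $\avg{A(x)B(y)\cdots}=\E[A^t(x)B^t(y)\cdots]$ of a few local fields does not depend on $t$ once the closed discs are disjoint.
An observable has \emph{spin} $k$ if it transforms under rotations like $\partial^k\phi(0)$.

For $F\in L^2$ depending on negative times, let $[F]\in\cH$ be its class.
Thus $\avg{[F],[G]}=\E[F^*G]$, where $F^*$ is the complex conjugate of the time reflection of $F$.
For $x_0<0$ put $A(x)\Omega=[A^t(x)]$ with $t$ small.
Translation by $y$ acts as $e^{y_0H-iy_1P}$.

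\begin{proposition}\label{prop:particles}
Theorem~\ref{thm:main}(ii) holds, with $m_a=m_{\bar a}=\bar m_a+O(\gamma)$.
Each $\phi_a$ is a local field, and
\begin{equation}\label{eq:KG}
\|(\mathsf M^2-\bar m_a^2)\phi_a(-t,0)\Omega\|\le C\gamma/t,\qquad t\le1.
\end{equation}
For light $a$, let $\Pi_a$ be the projection on the corresponding eigenspace.
Its range can be identified with $L^2(\R,dp)$ in such a way that
\begin{equation}\label{eq:wave}
\Pi_a\phi_a(x)\Omega=z_a\omega^{-1/2}e^{\fp\cdot x},\qquad\omega=(p^2+m_a^2)^{1/2},\qquad\fp=(\omega,-ip),
\end{equation}
where $z_a$ has a positive limit as $\gamma\to0$.
\end{proposition}

\subsection{The conserved charge}

Let $s=2$ for $A_r$ with $r\ge2$, and $s=7$ for $E_8$.
The field $O_a$ below plays the role of the commutator of $\phi_a$ with a charge of spin $s$.

\begin{proposition}\label{prop:charge}
There are local fields $O_a$ of spin $s$ and charge $\sigma_a$ such that, for $n\le3$ distinct points,
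\begin{equation}\label{eq:ward}
\sum_{k=1}^n\avg{\phi_{a_1}(x^1)\cdots O_{a_k}(x^k)\cdots\phi_{a_n}(x^n)}=0 .
\end{equation}
For light $a$ there are numbers $q_a$ with $\Pi_aO_a(x)\Omega=q_a\partial^s\Pi_a\phi_a(x)\Omega$ and $q_{\bar a}=(-1)^{s+1}q_a$.
Moreover $q_1\ne0$ for $A_r$, and $(q_1,q_2)\ne(0,0)$ for $E_8$.
\end{proposition}

The classical cubic couplings are $C_{abc}=\sum_in_i(\alpha_i\cdot e_a)(\alpha_i\cdot e_b)(\alpha_i\cdot e_c)$.
We call an ordered triple $(a,b,c)$ of light indices \emph{accessible} if $C_{abc}\ne0$ and there are real $\xi_a,\xi_b$ and $\ell>0$ with
\begin{equation}\label{eq:access}
\begin{gathered}
\xi_a+\xi_b=\bar m_c,\qquad\xi_a^2+\ell^2=\bar m_a^2,\qquad\xi_b^2+\ell^2=\bar m_b^2,\\
\ell^2<(\bar\mu_{\sigma_a}-\xi_a)(\bar\mu_{\sigma_b}-\xi_b).
\end{gathered}
\end{equation}
The first line says that the three masses form a triangle of height $\ell$ over the side $\bar m_c$.

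\begin{proposition}\label{prop:boot}
Let $(a,b,c)$ be accessible.
For small $\gamma$, and all complex numbers $\zeta_a,\zeta_b,\zeta_c$ with moduli $m_a,m_b,m_c$ and sum zero,
\begin{equation}\label{eq:boot}
q_a\zeta_a^s+q_b\zeta_b^s+q_c\zeta_c^s=0 .
\end{equation}
\end{proposition}

\section{One-particle states: proofs of Propositions \ref{prop:measure} and \ref{prop:particles}}

\subsection{Estimates uniform in the boundary condition}

We work on the lattice, with $\eps$ small.
Let $\pi$ be the conditional law of $\nu_{\eps,\Lambda}$ in $B_L\subset\Lambda$ given the field outside.
Since $V$ is convex, the Bakry--\'Emery criterion and the Herbst argument \cite{BGL} give
\begin{equation}\label{eq:BL}
\ent_\pi F^2\le2\E_\pi\avg{DF,G_LDF},\qquad\E_\pi e^{\phi(f)}\le e^{\E_\pi\phi(f)+\frac12\avg{f,G_Lf}}.
\end{equation}
We call the boundary values \emph{admissible} if they are bounded by $\eps^{-5}$.
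The first lemma shows that other boundary values are negligible.

\begin{lemma}\label{lem:crude}
Under $\nu_{\eps,\Lambda}$ we have $\E\max_{B_{L+1}}|\phi|^4\le C_{\gamma,L}\eps^{-8}$ and
\[
\E[F^2;\text{not admissible}]\le C_{\gamma,L}\,\eps^6\,\E\big[F^2+\|DF\|^2_{H^{-1}}\big].
\]
\end{lemma}

\begin{proof}
Let $\eta(x)=e^{-\operatorname{dist}(0,x)}$ and $Y=\|\eta\phi\|_{L^2}$.
The exponential growth of $V$ gives $DS(\eta^2\phi)\ge Y^2-C_\gamma\log^2(1/\eps)$.
The vector field $\phi\mapsto\eta^2\phi$ has divergence at most $C\eps^{-2}$.
Integrating by parts along it,
\[
\E[F^2Y^2]\le C_\gamma\eps^{-2}\E F^2+2\E\big[|F|\,Y\,\|DF\|_{L^2}\big].
\]
Since $\|DF\|_{L^2}\le C\eps^{-1}\|DF\|_{H^{-1}}$, we get $\E[F^2Y^2]\le C_\gamma\eps^{-2}\E[F^2+\|DF\|_{H^{-1}}^2]$.
Both claims follow from $\max_{B_{L+1}}|\phi|\le C_LY/\eps$. For the first one, take $F=1$ and then $F=Y$.
\end{proof}

Let $Q$ be the unit square centred at $0$, and let $\|\cdot\|_Q$ be the dual norm of $H^1(Q)$.

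\begin{lemma}\label{lem:local}
There is $K$ such that $\gamma|\E_\pi\phi|\le K$ on $B_{L-1}$, for all $L\ge4$, all $\gamma\le\gamma_0(L)$ and all admissible boundary values.
For every $\delta>0$ there is $L$ such that, under the same conditions,
\begin{equation}\label{eq:good}
\pi\big(\max_i\|M_i-1\|_Q>\delta\big)\le C_\delta\gamma^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\gamma\E_\pi\phi$ and $v_i=\E_\pi M_i$. Since $\E_\pi DS=0$, we have $\Delta u=\sum n_i\alpha_iv_i$.
We claim that, whenever $t\le1$ and $B_t(x)\subset B_L$,
\begin{equation}\label{eq:two}
-C\gamma^2\Big(1+\log\frac1t+t^2\max_{j,B_t(x)}v_j\Big)\le\log v_i(x)-\alpha_i\cdot u(x)\le C\gamma^2\log L .
\end{equation}
The upper bound is \eqref{eq:BL}. For $t\le\eps$ the lower bound is Jensen's inequality.
Otherwise let $g$ be the Green function of $B_t(x)$ with pole $x$, and shift the field by $k=\gamma\alpha_ig$.
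Jensen's inequality then gives
\[
\log v_i(x)\ge\alpha_i\cdot u(x)-\gamma^2c_\eps+2\gamma^2g(x)-\E_\pi[S(\phi+k)-S(\phi)-DS(k)].
\]
The last expectation is at most $\gamma^2g(x)+C\gamma^2t^2\max v_j$, and $g(x)\ge c_\eps-C\log(2/t)$. This proves \eqref{eq:two}.

We now use a barrier argument of Keller--Osserman type.
Let $U=|u|$. Then $\Delta U\ge\sum n_i(\alpha_i\cdot u/U)v_i$.
The negative terms of this sum are bounded, and some $i$ has $\alpha_i\cdot u\ge cU$.
Apply \eqref{eq:two} with $t=e^{-3U(x)}$.
We find constants $K_0,c_1>0$ such that
\begin{equation}\label{eq:KO}
U(x)\ge K_0\ \text{ and }\ U\le2U(x)\text{ on }B_t(x)\subset B_L\quad\Longrightarrow\quad\Delta U(x)\ge e^{c_1U(x)}.
\end{equation}
If $U(x)>\eps^{-5}$, then $B_t(x)=\{x\}$ and \eqref{eq:KO} excludes a maximum at $x$. Hence $U\le\eps^{-5}$ everywhere.

Fix $y\in B_{L-1}$, and put $d=1-|\cdot-y|^2$ and $\Psi=Kd^{-6}$ on $B_1(y)$, with $K$ large.
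Suppose that $U-\Psi$ has a positive maximum at $x$.
Then $d(x)>10\eps$, because $U\le\eps^{-5}$.
Also $t\le d(x)/100$, so that $U\le U(x)+\Psi-\Psi(x)\le2U(x)$ on $B_t(x)$.
Therefore
\[
e^{c_1\Psi(x)}\le\Delta U(x)\le\Delta\Psi(x)\le C\Psi(x)^{4/3},
\]
which is false for large $K$. Thus $U(y)\le K$.

By \eqref{eq:two} with $t=1$, we now have $v_i=e^{\alpha_i\cdot u}(1+O_L(\gamma^2))$ on $B_{L-2}$.
As $\sum n_i\alpha_i=0$, this gives $\Delta U\ge cU-O_L(\gamma^2)$ there.
By the maximum principle, $U\le Ce^{-cL}+O_L(\gamma^2)$ on $B_1$.
Choose $L$, and then $\gamma_0$, so that $|v_i-1|\le\delta/2$ on $Q$.
By \eqref{eq:BL}, for $x,y\in Q$,
\[
\E_\pi[M_i(x)M_i(y)]\le v_i(x)v_i(y)(1+O_L(\gamma^2))e^{2\gamma^2G_L(x,y)}.
\]
The kernel of the quadratic form $\|\cdot\|_Q^2$ is positive, with a logarithmic singularity.
Hence $\E_\pi\|M_i-v_i\|_Q^2=O_L(\gamma^2)$, and \eqref{eq:good} follows.
\end{proof}

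Take $L=4$. Since $u$ and $\Delta u$ are bounded on $B_3$, the function $u$ is bounded in $H^1(B_2)$.
For admissible boundary values and $f$ supported in $B_1$, we thus obtain
\begin{equation}\label{eq:cond}
\E_\pi e^{\gamma\phi(f)}\le e^{K\|f\|_{L^1}+\frac12\gamma^2\avg{f,G_4f}},\qquad\E_\pi|\phi(f)|^2\le C_\gamma\|f\|_{H^{-1}}^2 .
\end{equation}

\subsection{The Helffer--Sj\"ostrand operator}

Let $\Lambda$ be a torus.
Put $\mathsf K=\bar m(-\Delta+\bar m^2)^{-1}$, and let $\cL\ge0$ be the operator of the Dirichlet form $\cE(F)=\E\avg{DF,\mathsf KDF}$.
This form is comparable to $\E\|DF\|^2_{H^{-1}}$.
It is chosen so that, for the massive free field, the eigenvalues of $\cL$ are the sums of classical masses.
Differentiating the equation $\cL f=G-\E G$ gives the formula of \cite{HS},
\begin{equation}\label{eq:HS}
\cov(F,G)=\E\avg{DF,\mathsf A^{-1}DG},\qquad\mathsf A=\mathsf K^{-1}\cL-\Delta+V''.
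\end{equation}
The matrix $V''$ has no uniform positive lower bound. The term containing $\cL$ makes up for this.

\begin{lemma}\label{lem:HS}
Let $\delta>0$. If $\gamma\le\gamma_0(\delta)$, $\eps\le\eps_0(\gamma,\delta)$ and the torus is large, then $\mathsf A\ge(1-\delta)\mathsf K^{-1}(\cL+\bar m)$.
\end{lemma}

\begin{proof}
We have $V''-\bar m^2=\sum n_i\alpha_i\alpha_i^T(M_i-1)$.
After summing over unit squares and renaming $\delta$, it suffices to show, for real functions $f(x,\phi)$, that
\begin{equation}\label{eq:square}
\E\int_Qf^2(M_i-1)\ge-C\delta\Big(\E\|f\|^2_{H^1(Q)}+\int_Q\cE(f(x))\,dx\Big).
\end{equation}
Let $\tilde f=e^{\delta\Delta}f$, with Neumann conditions on $Q$. From $f^2\ge2f\tilde f-\tilde f^2$ we get
\[
\int_Qf^2(M_i-1)\ge-\|f-\tilde f\|_{L^2}^2-\|M_i-1\|_Q\|2f\tilde f-\tilde f^2\|_{H^1}\ge-(\delta+C_\delta\|M_i-1\|_Q)\|f\|_{H^1}^2 .
\]
This is enough outside the event $\mathcal B=\{\|M_i-1\|_Q>\delta/C_\delta\}$.

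On $\mathcal B$ we lose at most $F^2$, where $F=\|f\|_{L^2(Q)}$ satisfies $\cE(F)\le\int_Q\cE(f(x))dx$.
By Lemma~\ref{lem:local} there is $L=L(\delta)$ with $\pi(\mathcal B)\le\gamma$ for admissible boundary values.
The entropy inequality then gives
\[
\E_\pi[F^2;\mathcal B]\le\frac{\ent_\pi F^2+\E_\pi F^2}{\log(1/\gamma)}.
\]
Use \eqref{eq:BL} and $G_L\le C_L\mathsf K$, and use Lemma~\ref{lem:crude} for the other boundary values.
We obtain $\E[F^2;\mathcal B]\le\delta(\E F^2+\cE(F))$ for small $\gamma$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Lemma~\ref{lem:HS} gives \eqref{eq:P} on tori.
If $d$ is $1$-Lipschitz, conjugation by $e^{\theta d(x)}$ changes the real part of $\mathsf A$ by at most $C\theta^2(\cL+1)$.
For a small fixed $\theta$, the real part therefore stays above a positive constant.
So if $F$ and $G$ depend on sets at distance $R$, then
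\begin{equation}\label{eq:decay}
|\cov(F,G)|^2\le Ce^{-2\theta R}\,\E\|DF\|_{L^2}^2\,\E\|DG\|_{L^2}^2 .
\end{equation}
Convergence, the symmetries and the formula for $\E[F\mid\cF_t]$ are proved in Appendix~\ref{app}.
The bounds \eqref{eq:P} and \eqref{eq:decay} pass to the limit, and \eqref{eq:exp} follows from \eqref{eq:cond}.
Finally, \eqref{eq:DS} is Gaussian integration by parts under the conditional law in a disc, together with a partition of unity.
In particular it also holds conditionally on $\cF_t$ when $g$ is supported in $B_t$.
\end{proof}

\subsection{Comparison with the massive free field}

\begin{lemma}\label{lem:small}
Under $\nu$ we have $\E\phi=O(\gamma)$. For $|f|\le1$ supported in $B_t$,
\begin{equation}\label{eq:taylor}
M_i(f)-\int f-\gamma\alpha_i\cdot\phi(f)=\gamma^2O(t^{2-}).
\end{equation}
As $\gamma\to0$, the measure $\nu$ converges to the Gaussian measure with covariance $(-\Delta+\bar m^2)^{-1}$.
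\end{lemma}

\begin{proof}
By \eqref{eq:exp}, the $n$-point densities of $M_i$ in $B_1$ are at most $C_n\prod_{k<l}|x^k-x^l|^{-\gamma^2/\pi}$.
The Poincar\'e inequality implies $\|F-\E F\|_p\le C_p\big\|\|DF\|_{H^{-1}}\big\|_p$, also for $F$ with values in a Hilbert space.
By \eqref{eq:DS} with $F=1$ and translation invariance, $\E V'=0$.
Hence $\E M_i=v$ does not depend on $i$.

Since $DM_i(f)=\gamma\alpha_ifM_i$, we get $V'(f)=O(t^{2-})$.
In the same way $\|f(M_i-v)\|_{H^{-1}}=\gamma O(t^{2-})$.
Indeed, the squared Hilbert--Schmidt norm of its gradient is $2\gamma^2\iint ff\,\mathsf C^2\,dM_i\,dM_i$, where $\mathsf C$ is the kernel of $(1-\Delta)^{-1}$.
A further application gives
\[
M_i(f)-v\int f-\gamma v\,\alpha_i\cdot(\phi-\E\phi)(f)=\gamma^2O(t^{2-}).
\]

It remains to estimate $v$ and $\E\phi$.
We have $\rho\,\partial_\rho\chi_\rho=-\Delta g_\rho$, where $g_\rho$ is uniformly bounded and supported in $B_\rho$.
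By \eqref{eq:DS} and the choice of $c_\rho$,
\[
\rho\,\partial_\rho\E M_{i,\rho}(0)=-\gamma\cov\big(\alpha_i\cdot V'(g_\rho),M_{i,\rho}(0)\big)=O(\gamma^2\rho).
\]
Thus $v=\E M_{i,1}(0)+O(\gamma^2)$.
By \eqref{eq:P} and the boundedness of $\gamma\E\phi$, this means $\gamma\alpha_i\cdot\E\phi=\log v+O(\gamma^2)$ for all $i$.
Summing with weights $n_i$ gives $\log v=O(\gamma^2)$, and then $\E\phi=O(\gamma)$. This proves \eqref{eq:taylor}.

In particular $V'=\bar m^2\phi+O(\gamma)$.
Every limit point as $\gamma\to0$ therefore satisfies \eqref{eq:P} and the integration by parts formula of the massive free field, and these characterise it.
\end{proof}

\subsection{Counting states below the threshold}

\begin{proof}[Proof of Proposition~\ref{prop:particles}]
Let $\mu=\bar\mu_\sigma-\delta$, and let $N_\sigma$ be the number of light indices of charge $\sigma$.
We apply Lemma~\ref{lem:HS} with some $\delta'$ much smaller than $\delta$.

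\emph{Step 1: a second order Poincar\'e inequality.}
On a torus, let $g_\sigma$ be the infimum of $\cE(F)/\var F$ over $F$ of charge $\sigma$.
For such $F$, let $w_a$ be the component of $\mathsf K^{1/2}DF$ given by differentiation in $\phi_a$.
It has charge $\sigma-\sigma_a$, and $\cE(F)=\sum_a\E\|w_a\|^2$.
By \eqref{eq:HS} and Lemma~\ref{lem:HS},
\begin{equation}\label{eq:second}
(1-\delta')\var F\le\sum_{a\colon\sigma_a=\sigma}\frac{\|\E w_a\|^2}{\bar m_a}+\sum_a\frac{\E\|w_a-\E w_a\|^2}{\bar m_a+g_{\sigma-\sigma_a}}.
\end{equation}
So $g_\sigma/(1-\delta')$ is at least the smallest denominator in \eqref{eq:second}.
Iterating this a bounded number of times, starting from $g_\sigma\ge0$, gives $\bar m_a+g_{\sigma-\sigma_a}\ge\bar\mu_\sigma-C\delta'$ for all $a$ and $\sigma$.
Hence
\begin{equation}\label{eq:second2}
(\bar\mu_\sigma-C\delta')\var F\le\cE(F)+C\sum_{a\text{ light},\ \sigma_a=\sigma}\|\E w_a\|^2 .
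\end{equation}

\emph{Step 2: the transfer operator.}
Send the time period to infinity.
The time slices then form a reversible Markov chain, with a positive compact transition operator $T=e^{-\eps H}$.
Let $F$ depend on one slice, and let $D'F$ be its gradient in $L^2$ of the slice.
The equal time part of $\mathsf K$ is at most $1/2$.
So \eqref{eq:second2} holds with $\cE(F)$ replaced by $\frac12\E\|D'F\|^2$ and $\E w_a$ replaced by $\E D_a'F$.

Given a slice $\varphi$, the next slice $\varphi'$ has density $e^{-\|\varphi-\varphi'\|^2/2\eps}$ times a log-concave function, by Pr\'ekopa's theorem.
Its covariance is at most $\eps$ by the Brascamp--Lieb inequality \cite{BL}.
Since $D'TG=\eps^{-1}\cov(\varphi',G\mid\varphi)$, we obtain $\E\|D'TG\|^2\le\eps^{-1}(\|G\|_2^2-\|TG\|_2^2)$.
For $F$ in the spectral subspace $\{0<H<\mu\}$, this gives
\[
\tfrac12\E\|D'F\|^2\le\frac{e^{2\eps\mu}-1}{2\eps}\var F .
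\]
For small $\eps$, comparison with \eqref{eq:second2} shows that such an $F$ of charge $\sigma$ is determined by the $N_\sigma$ functions $\E D'_aF$.
If $F$ has spatial momentum $p$, each of them is a multiple of one plane wave.
So there are at most $N_\sigma$ independent states with charge $\sigma$, momentum $p$ and energy in $(0,\mu)$.

\emph{Step 3: the limit.}
Let $F_1,\dots,F_n$ be centred smooth cylinder functions of charge $\sigma$ with bounded gradients, depending on negative times. Write
\[
\int e^{ip\xi}\avg{[F_j],e^{-tH-i\xi P}[F_k]}\,d\xi=\int e^{-tE}\varrho_{jk}(dE,p).
\]
On the lattice, Step 2 shows that the positive matrix measure $\varrho(\cdot,p)$, restricted to $E<\mu$, is a sum of at most $N_\sigma$ atoms of rank one.
By \eqref{eq:decay}, the left side converges for each $t\ge0$ as the regularisation is removed and the lattice momenta tend to $p$.
The measures therefore converge weakly, and the same description holds under $\nu$.

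\emph{Step 4: existence of the shells.}
By \eqref{eq:DS}, $\rho\,\partial_\rho\E[\phi_\rho(0)\mid\cF_t]=-\E[V'(g_\rho)\mid\cF_t]=O(\rho^{2-})$ for $\rho\le t$.
The limit as $\rho\to0$ defines $\phi$ as a local field.

The two-point function of $\phi_a$ has a K\"all\'en--Lehmann representation, which is the same for $a$ and $\bar a$.
Averaging $\phi_a(x)\Omega$ against $\chi_{t/2}$ multiplies it by a function of $\mathsf M$ which is at least $1$.
By \eqref{eq:DS}, the averages of $(-\Delta+\bar m_a^2)\phi_a$ and of $\bar m_a^2\phi_a-e_a\cdot V'$ define the same vector.
Thus \eqref{eq:taylor} gives \eqref{eq:KG}.
By Lemma~\ref{lem:small}, the norm of $\phi_a(-1,0)\Omega$ has a positive limit as $\gamma\to0$.
So the mass spectrum of this vector has a point within $O(\gamma)$ of $\bar m_a$.

For light $a$, Step 3 shows that this point is an atom $m_a$.
Light indices of the same charge have distinct classical masses.
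For small $p$, these $N_\sigma$ atoms therefore exhaust the rank allowed by Step 3, whichever other $F_j$ are included.
As cylinder functions are dense, there are no other states with small momentum and energy below $\mu$.
Lorentz invariance now gives Theorem~\ref{thm:main}(ii) and \eqref{eq:wave}.
Finally $(1-\Pi_a)\phi_a(-1,0)\Omega=O(\gamma)$ by \eqref{eq:KG}, so $z_a$ converges to its free value.
\end{proof}

\section{The conserved current: proof of Proposition \ref{prop:charge}}

\subsection{Algebraic input}

Consider polynomials in vector variables $u'=u^{(1)},u''=u^{(2)},\dots$.
We give $u^{(k)}$ the weight $k$, set $\partial u^{(k)}=u^{(k+1)}$, and write $J_k$ for the gradient of $J$ in $u^{(k)}$.
We need $J^\hbar$ of weight $s+1$ and $P_i^\hbar$ of weight $s-1$ such that, for $0\le i\le r$,
\begin{equation}\label{eq:screen}
\res_{x=0}\Big[J^\hbar\Big(\big(u^{(k)}+\hbar(k-1)!\,x^{-k}\alpha_i\big)_k\Big)\exp\Big(\sum_{k\ge1}\frac{x^k}{k!}\alpha_i\cdot u^{(k)}\Big)\Big]=\hbar(\partial+\alpha_i\cdot u')P_i^\hbar .
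\end{equation}
This says that the integral of $J^\hbar$ commutes with the screening operators.
If the coefficients are smooth at $\hbar=0$, the first order in $\hbar$ gives the classical conservation law
\begin{equation}\label{eq:classical}
\sum_kJ^0_k\cdot\partial^{k-1}\sum_in_i\alpha_ie^{\alpha_i\cdot u}=\partial\sum_in_iP_i^0e^{\alpha_i\cdot u}.
\end{equation}

\begin{lemma}\label{lem:algebra}
There is a solution of \eqref{eq:screen}, smooth in $\hbar$ near $0$, for which $J^\hbar$ has charge zero and no linear term.
The quadratic part $\bar J$ of $J^0$ satisfies
\[
e_a\cdot\sum_k(-\partial)^{k-1}\bar J_k=\lambda_a\,e_a\cdot u^{(s)},
\]
where $\lambda_1\ne0$ for $A_r$ and $(\lambda_1,\lambda_2)\ne(0,0)$ for $E_8$.
\end{lemma}

\begin{proof}
For $A_r$, let $\varpi(v,w)=\sum_{j<k}(v^jw^k-v^kw^j)$.
On the hyperplane $\sum w^j=0$ we have $\varpi(\alpha_j,w)=w^j+w^{j+1}$ for all $j$ modulo $\sh$. Take
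\[
J^\hbar=\varpi(u',u'')+\frac2{3(1+\hbar)}\sum_j(u'^{\,j})^3,\qquad P_j=u'^{\,j}+u'^{\,j+1}.
\]
The first term of $J^\hbar$ contributes $\hbar(\partial-\alpha_j\cdot u')P_j$ to the residue, and the second contributes $2\hbar(\alpha_j\cdot u')P_j$.
This proves \eqref{eq:screen}.
The form $\varpi$ is invariant under the cyclic shift, and $|\lambda_a|=2|\cot(\pi a/\sh)|$.

For $E_8$ we use the theorem of Feigin and Frenkel \cite[Section 4.7]{FF}:
for generic $\hbar$ and each exponent $s$, equation \eqref{eq:screen} has a solution in which $J^\hbar$ is not a total derivative.
Their proof covers the case of odd exponents and even Coxeter number, which includes $E_8$, and $7$ is an exponent.

In root coordinates, \eqref{eq:screen} is a finite linear system over $\mathbb Q[\hbar]$.
We may thus take $J^\hbar$ with coefficients in $\mathbb Q[\hbar]$, in a fixed complement of the total derivatives spanned by monomials, and with $J^0\ne0$.
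Then $P_i^\hbar$ is also polynomial in $\hbar$, since $\partial+\alpha_i\cdot u'$ is injective.

Let $n\ge2$ be the lowest degree occurring in $J^0$.
Let $\Sigma(\zeta)$ be the polarisation of that part, evaluated on the functions $e_{a_l}e^{\zeta_lz}$ for $1\le l\le n$.
The terms of degree $n$ in \eqref{eq:classical} give
\[
\Sigma(\zeta)\sum_l\bar m_{a_l}^2/\zeta_l=0\qquad\text{whenever }\sum_l\zeta_l=0 .
\]
If $n\ge3$, then $\Sigma$ vanishes on this hyperplane, so the part of degree $n$ is a total derivative. This is excluded.
Hence $n=2$.
Up to a total derivative, $\bar J=\frac12u'\cdot\lambda u^{(7)}$ for a rational symmetric operator $\lambda\ne0$, which commutes with $\bar m^2$ by the last display.
As $\bar m^2$ has simple spectrum, $\lambda$ is a rational polynomial in $\bar m^2$.
The characteristic polynomial of $\bar m^2$ is \cite{BCDS,Kos}
\[
(y^4-30y^3+300y^2-1080y+720)(y^4-30y^3+240y^2-720y+720).
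\]
Both factors are irreducible, by Eisenstein's criterion at $5$. The first vanishes at $\bar m_1^2$ and the second at $\bar m_2^2$.
So $\lambda_1=\lambda_2=0$ would force $\lambda=0$.
\end{proof}

Set $\hbar=\gamma^2/4\pi$ and $J(\phi)=\gamma^{-2}J^\hbar(\gamma\phi)$, where $u^{(k)}$ is read as $\partial^ku$. The regularised current is
\begin{equation}
J_\rho=J(\phi_\rho),\qquad\Theta_\rho=\frac1{4\gamma^2}\sum_in_iP_i^\hbar(\gamma\phi_\rho)M_{i,\rho}.
\end{equation}
By \eqref{eq:classical}, $\sum n_iP_i^0$ has no linear part.
Hence there is no singularity as $\gamma\to0$: the pair tends to $\bar J(\phi_\rho),\bar\Theta(\phi_\rho)$ with $\bar\Theta$ quadratic.
The quadratic part of \eqref{eq:classical} shows that, for smooth $\phi$,
\begin{equation}\label{eq:freecons}
\bar\partial\bar J-\partial\bar\Theta=\frac14\sum_k\bar J_k\cdot\partial^{k-1}(\Delta-\bar m^2)\phi .
\end{equation}

\subsection{Observables with spin}

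The variable $J_\rho$ has size $\rho^{-s-1}$.
We show that, seen from distance $1$, an observable of spin $k$ in $B_\rho$ gains almost the factor $\rho^k$.

Given $k\ge1$, let $\theta=k/(k+1)$, and fix $n$ with $k\theta^n\le1/(2k+2)$.
Put $R_j=\rho^{\theta^j}$ and $R=R_n^{1/2}$.
Let $\mu^c$ be the free field in $B_R$ with constant boundary value $c$, where $|c|+e^{\gamma|c|}\le\rho^{-\eta'}$.
In this subsection, a bound $O(\rho^{l-})$ under $\mu^c$ is uniform in $c$, and its loss is made small by taking $\eta'$ and then $\gamma$ small.

\begin{lemma}\label{lem:spin}
Let $F=F_\rho$ depend on the field in $B_\rho$ and have spin $k$.
Suppose that $F=O(\rho^{-k-})$ under $\nu$ and under $\mu^c$, and that $\E^0_{R_1}F=O(\rho^{1-k-})$ under $\mu^c$.
There are $\kappa,N>0$, depending only on $k$, such that for each $p$ and small $\gamma$,
\[
\big\|\E[F\mid\cF_t]\big\|_p\le C\rho^\kappa t^{-N},\qquad\rho\le t\le1 .
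\]
\end{lemma}

\begin{proof}
Let $\kappa=1/(4k+4)$. We may assume that $\rho$ is small.
For $t\le R$ the claim follows from $F=O(\rho^{-k-})$ if $N$ is large.
By Jensen's inequality it is enough to prove the bound $C\rho^\kappa$ for $t=R$.

We begin with a free field estimate. If $G$ has spin $k$ and depends on $\bar B_{t'}$, then under $\mu^c$
\begin{equation}\label{eq:contract}
\|\E^0_tG\|_p\le C_p(t'/t)^k\|G\|_p,\qquad t'\le t\le R,\quad p\ge2.
\end{equation}
Indeed, we may replace $G$ by $\E^0_{t'}G$, which is a function of the Fourier modes on the circle of radius $t'$.
Different modes are independent, and the $l$-th modes on the two circles have correlation at most $(t'/t)^{|l|}$.
In a Hermite polynomial of spin $k$, the numbers $|l|$ add up to at least $k$.
For a fixed zero mode this gives \eqref{eq:contract} with $p=2$, and hypercontractivity gives all $p$.
On the zero mode, $\E^0_t$ acts as a contraction.

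Let $\tilde V=V-\gamma^{-2}\sum n_i$.
For $\rho\le t\le R$ and $A\subset B_t$ we have $\tilde V(A)=t^2O(\rho^{0-})$.
Under $\nu$ this follows from \eqref{eq:taylor} and $\sum n_i\alpha_i=0$.
Under $\mu^c$ it follows in the same way from the Gaussian Poincar\'e inequality, since $\E M_i(x)=e^{\gamma\alpha_i\cdot c}(R-|x|^2/R)^{\gamma^2/2\pi}$.

Divide $B_R$ into $A_1=B_{R_1}$, the annuli $A_j=B_{R_j}\setminus B_{R_{j-1}}$ for $2\le j\le n$, and $A_{n+1}=B_R\setminus B_{R_n}$. Define
\[
w_j=e^{-\tilde V(A_j)}\mathbf 1_{|\tilde V(A_j)|\le1},\qquad F_0=F,\qquad F_j=\E^0_{R_j}[F_{j-1}w_j].
\]
Each $F_j$ has spin $k$, and $|w_j-1|\le2|\tilde V(A_j)|$.
Since $R_1^2\le\rho$, the hypotheses give $F_1=O(\rho^{1-k-})$ under $\mu^c$.
Since $R_j^2\le R_j=(R_{j-1}/R_j)^k$, each later step gains the factor $(R_{j-1}/R_j)^k$, by \eqref{eq:contract} and H\"older's inequality. Thus
\[
F_n=(R_1/R_n)^kO(\rho^{1-k-})=O(\rho^{2\kappa-})\qquad\text{under }\mu^c .
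\]

We return to $\nu$. Let $h$ be the harmonic extension in $B_R$, and let $Z=\E^0_Re^{-\tilde V(B_R)}$.
By Jensen's inequality, \eqref{eq:P} and \eqref{eq:exp},
\[
-\log Z\le C\int_{B_R}|h|^2e^{2\gamma|h|}=O(R^{2-}).
\]
Let $\mathcal G$ be the event that $|\tilde V(A_j)|\le1$ for all $j$.
Let $\mathcal G'$ be the event that $Z\ge1/2$ and $\sup_{B_{R/2}}|h|+e^{\gamma|h(0)|}\le\rho^{-\eta'}$.
By Markov's inequality, for small $\gamma$ their complements have probability below any prescribed power of $\rho$. They can therefore be discarded by H\"older's inequality.
On $\mathcal G'$, with $c=h(0)$,
\[
\big|\E[F\mathbf 1_{\mathcal G}\mid\cF_R]\big|=Z^{-1}\big|\E^0_R[F_nw_{n+1}]\big|\le C\,\E^0_R|F_n|\le C\|F_n\|_{L^2(\mu^c)}\le C\rho^\kappa .
\]
The second inequality is the Cameron--Martin formula.
It applies because $F_n$ depends only on $\bar B_{R^2}$, and $h-c$, cut off outside $B_{2R^2}$, has Dirichlet energy at most $CR^2\rho^{-2\eta'}\le C$.
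\end{proof}

\subsection{The Ward identity}

\begin{lemma}\label{lem:current}
The limits $J^t=\lim_{\rho\to0}\E[J_\rho(0)\mid\cF_t]$ and $\Theta^t=\lim_{\rho\to0}\E[\Theta_\rho(0)\mid\cF_t]$ exist in $L^p$, uniformly in $\gamma$, and are local fields.
Moreover $\E[(\bar\partial J_\rho-\partial\Theta_\rho)(0)\mid\cF_t]\to0$ in $L^p$.
\end{lemma}

\begin{proof}
For the Dirichlet free field $X$ in $B_t$, rotation invariance shows that the variables $\partial^kX_\rho(0)$, $k\ge1$, have zero bilinear covariance with each other and with $X_\rho(0)$.
Hence, for every polynomial $P$ in these derivatives and all $\rho\le t$,
\begin{equation}\label{eq:mart}
\E^0_tP(\phi_\rho)=P(h),\qquad\E^0_t[P(\phi_\rho)M_{i,\rho}]=t^{\gamma^2/2\pi}P(h)e^{\gamma\alpha_i\cdot h}\qquad\text{at }0 .
\end{equation}
So for $\rho/2\le\rho'\le\rho$, the differences $J_\rho-J_{\rho'}$ and $\Theta_\rho-\Theta_{\rho'}$ are annihilated by $\E^0_t$.
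They have spins $k=s+1$ and $k=s-1$, and are $O(\rho^{-k-})$ by \eqref{eq:P} and \eqref{eq:exp}.
Lemma~\ref{lem:spin} and summation over dyadic $\rho$ prove the first claim.

Next, $\bar\partial J_\rho=\frac14\sum_kJ_k(\phi_\rho)\cdot\partial^{k-1}\chi_\rho*\Delta\phi$.
By \eqref{eq:DS}, at $0$ it has the same conditional expectation as
\[
Y_\rho=\frac14\sum_kJ_k(\phi_\rho)\cdot\partial^{k-1}\chi_\rho*V'.
\]
There is no contact term, because $\int\partial^{k-1}\chi_\rho\,\partial^l\chi_\rho=0$ for $l\ge1$.
We claim that, for $t=\rho^{s/(s+1)}$ and under $\mu^c$,
\begin{equation}\label{eq:claim}
\gamma\,\E^0_t[(Y_\rho-\partial\Theta_\rho)(0)]=t^{-s-1}O(\rho^{1-})=O(\rho^{1-s-}).
\end{equation}
Given this, Lemma~\ref{lem:spin} with $k=s$ completes the proof.

To prove \eqref{eq:claim}, apply the Cameron--Martin formula to the factor $M_i(dx)$ in $V'$.
It shifts the field by $\gamma\alpha_iG_t(\cdot,x)$ and leaves the weight $e^{\gamma\alpha_i\cdot h(x)}(t-|x|^2/t)^{\gamma^2/2\pi}$.
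Let $\Gamma=-\frac1{2\pi}\chi_\rho*\log|\cdot|$.
The shift adds to $\partial^k\phi_\rho(0)$ the vector $\gamma\alpha_i$ times the sum of $(\partial^k\Gamma)(-x)$ and a multiple of $\bar x^kt^{-2k}$.
Thus $\gamma\E^0_tY_\rho$ is a finite sum of integrals $\int f(x)g(x)dx$ of the following kind.
For some $0\le l\le s$, the function $f$ is supported in $B_\rho$, is $O(\rho^{-l-2})$, and is $x^{-l}$ times a radial function.
The function $g$ does not involve $\chi_\rho$, and its derivatives of order $l+1$ on $B_{t/2}$ are $t^{-s-1}O(\rho^{0-})$.

Expand $g$ to order $l$. The remainder contributes $t^{-s-1}O(\rho^{1-})$, and only the monomial $x^l$ has a non-zero integral.
Up to the error in \eqref{eq:claim}, we may therefore set $\bar x=0$ in $g$. Put
\[
\Phi_i(x)=J\big(h+\gamma\alpha_i\Gamma(\cdot-x)\big)(0),\qquad E_i(x)=t^{\gamma^2/2\pi}\exp\Big(\gamma\sum_{k\ge0}\frac{x^k}{k!}\alpha_i\cdot\partial^kh(0)\Big).
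\]
Since $\bar\partial\partial\Gamma=-\chi_\rho/4$, the main term of $\E^0_tY_\rho$ is $\gamma^{-2}\sum n_i\int E_i\,\bar\partial\Phi_i$.
For $|x|\ge\rho$ we have $(\partial^k\Gamma)(-x)=(k-1)!/(4\pi x^k)$.
By Stokes' formula and \eqref{eq:screen}, the main term equals
\[
\frac1{4\gamma^2}\sum_in_i\big((\partial+\alpha_i\cdot u')P_i^\hbar\big)(\gamma h)\,E_i(0).
\]
By \eqref{eq:mart}, this is $\E^0_t\partial\Theta_\rho(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:charge}]
Apply Stokes' formula at positive $\rho$, and then Lemma~\ref{lem:current}.
Inside a correlation, the integral of $J\,dz+\Theta\,d\bar z$ over a closed contour is then seen to depend only on the homology class of the contour in the complement of the other insertions.
Consequently
\[
O_a^t=\oint_{|z|=t/2}\big(J^{t/8}(z)\,dz+\Theta^{t/8}(z)\,d\bar z\big)\,\phi_a^{t/8}(0)
\]
is a local field of spin $s$ and charge $\sigma_a$.
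The sum in \eqref{eq:ward} equals the integral over an arbitrarily large circle.
The fields $J$ and $\Theta$ have mean zero by rotation invariance, and $H$ has a gap by \eqref{eq:decay}.
So the integrand decays exponentially with the radius, and \eqref{eq:ward} follows.

For $x_0>0$, the function $\avg{\phi_{\bar a}(x)O_a(0)}$ is the Laplace transform of a measure on the energy-momentum spectrum.
Covariance under infinitesimal rotations says that this measure is homogeneous of degree $s$ under boosts.
On the shell $m_a$ it is therefore a constant $q_a$ times the measure obtained from $\partial^s\phi_a$ in place of $O_a$.
Since the eigenspace is irreducible, this gives the formula for $\Pi_aO_a(x)\Omega$.
The relation between $q_a$ and $q_{\bar a}$ is the part of \eqref{eq:ward} with $n=2$ carried by this shell.

Finally, let $\gamma\to0$ in $\avg{O_a(x)\phi_{\bar a}(y)}$.
The convergence as $\rho\to0$ is uniform in $\gamma$, so the two limits can be exchanged.
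By Lemma~\ref{lem:small}, the result is the same correlation for the massive free field with the current $(\bar J,\bar\Theta)$.
By Wick's rule, \eqref{eq:freecons} and Stokes' formula, it equals $-\frac i2\lambda_a\partial_x^s(-\Delta+\bar m_a^2)^{-1}(x,y)$.
The spectrum outside the shell contributes $O(\gamma)$, by \eqref{eq:KG}.
Hence $q_a\to-\frac i2\lambda_a$, and Lemma~\ref{lem:algebra} gives the last assertion.
\end{proof}

\section{The bootstrap equation: proof of Proposition \ref{prop:boot}}\label{sec:boot}

Three stable particles can be on shell together only at complex momenta.
We put the particle $c$ on shell first, and reach the other two shells by a Laplace transform.
Condition \eqref{eq:access} will ensure that this transform converges.

Let $I$ be a short interval of momenta around $0$, independent of $\gamma$.
We regard $L^2(I)$ as a subspace of $\Pi_c\cH$, and put $\omega_+=\max_I\omega$.
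Let $\tau_T$ be translation by $T$ in time.
For $\psi\in L^2(I)$ and $F\in L^2(\nu)$ depending on times greater than $-T$, define
\[
\avg F_\psi=\avg{[(\tau_TF)^*],e^{TH}\psi}.
\]
This does not depend on $T$. For a vector $[G]$ from the distant past in place of $\psi$, the same formula gives $\E[FG]$.

\subsection{Local fields on one-particle states}

Let $B\in L^p$ depend on times in $[-t,t]$, and put $T_B[F]=[\tau_{-t}(B\,\tau_{-t}F)]$.
Formally $T_B=e^{-tH}Be^{-tH}$.
We extend $T_B$ to a closed operator, namely the adjoint of $T_{B^*}$ on classes of bounded functions.

\begin{lemma}\label{lem:operator}
Let $\vartheta=2^{-j-1}$ and $p\ge4/\vartheta$.
For $F\in L^4$ depending on negative times, the vector $T_Be^{-wH}[F]$ is analytic in a sector $|\im w|<c\re w$.
In this sector and at $w=0$,
\begin{equation}\label{eq:interp}
\|T_Be^{-wH}[F]\|\le C\|B\|_p\,\|[F]\|^{1-\vartheta}\|F\|_4^\vartheta .
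\end{equation}
\end{lemma}

\begin{proof}
We use multiple reflections as in \cite{GJ}, and one continuation step as in \cite{OS}.
Let $X=T_{B^*}T_B$ and $\Xi_w=e^{-wH}[F]$.
For $w\ge0$, repeated use of the Cauchy--Schwarz inequality followed by H\"older's inequality gives
\[
\|X\Xi_w\|\le\|\Xi_w\|^{1-2\vartheta}\|X^{2^j}\Xi_w\|^{2\vartheta}\le\|B\|_p^2\,\|[F]\|^{1-2\vartheta}\|F\|_4^{2\vartheta}.
\]
Consider $k(w,w')=\avg{T_B\Xi_w,T_B\Xi_{w'}}$ for $w,w'\ge0$.
When one variable is real, $k$ extends in the other to the right half plane.
It is bounded there by $K=\|B\|_p^2\|[F]\|^{2-2\vartheta}\|F\|_4^{2\vartheta}$.

Bernstein's theorem \cite{JP} states that a function on a product of intervals, which extends with a uniform bound to an ellipse in each variable separately, is jointly analytic near the product, with a comparable bound.
Apply it on $[w/2,2w]^2$. We get
\[
\|\partial_w^nT_B\Xi_w\|^2=\partial_w^n\partial_{w'}^nk(w,w)\le CK\,n!^2(c'w)^{-2n}.
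\]
Summing the Taylor series proves the lemma.
\end{proof}

For light $a$, define
\[
d_a(y)=\prod_{a'}(y+m_{a'}^2),\qquad A_a=d_a(-\Delta)\phi_a,
\]
where $a'$ runs over the other light indices of charge $\sigma_a$. For $A_r$ the product is empty.
The only shell created by $A_a$ is $m_a$.

Given $\psi\in L^2(I)$, choose a test function $g_0$ with times in $(-2,-1)$ and spatial momenta in $I$ such that $\Pi_c[A_c(g_0)]=\psi$.
Let $g_n$ be obtained from $g_0$ by applying the Fourier multiplier $e^{n\omega}$ and translating by $-n$ in time.
By Proposition~\ref{prop:particles} and \eqref{eq:P}, for some $\eta>0$,
\[
\|[A_c(g_n)]-\psi\|\le Ce^{-\eta n}\|\psi\|,\qquad\|A_c(g_n)\|_4\le Ce^{\omega_+n}\|\psi\|.
\]
We now fix $\vartheta$, and with it $p$, so that $\vartheta\omega_+<(1-\vartheta)\eta/2$.
Applying \eqref{eq:interp} to successive differences gives
\begin{equation}\label{eq:Tpsi}
\|T_B\psi\|\le C\|B\|_p\|\psi\|,\qquad\big\|T_Be^{-wH}([A_c(g_n)]-\psi)\big\|\le Ce^{-cn}\|B\|_p\|\psi\|,
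\end{equation}
uniformly in the sector and in $\gamma$.

\subsection{Decay of the wave function}

\begin{lemma}\label{lem:wave}
Let $A,B$ have definite spin, and be linear combinations of derivatives of local fields.
Suppose that $A(x)\Omega$ and $B(x)\Omega$ have mass spectrum in $[\mu_A,\infty)$ and $[\mu_B,\infty)$, and that
\[
\|A(-t,0)\Omega\|+\|B(-t,0)\Omega\|\le\mathsf a\,t^{-N},\qquad t\le1.
\]
Put $k_*=(\mu_A-\mu_B+\omega_+)/2$ and $\varrho=(\mu_A+\mu_B-\omega_+)/2$, and assume $\varrho>0$.
Then $f(x)=\avg{A(x)B(0)}_\psi$ is smooth for $x\ne0$, and for every $\eta>0$,
\begin{equation}\label{eq:wavebound}
|f(x)|\le C_\eta\,\mathsf a\,\|\psi\|\,e^{-k_*x_0-(\varrho-\eta)|x|},\qquad|x|\ge5 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: complex time.}
For $\re w>0$ and $t=\min(1,\re w/3)$, we have
\[
f(w,\xi)=\avg{A^*(-t,0)\Omega,\ e^{-(w-2t)H+i\xi P}\,T_{B^t}e^{tH}\psi}.
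\]
Derivatives of $B$ only insert powers of $H$ and $P$, at the cost of powers of $1/t$.
Rotation by $\pi$ shows that $A^*\Omega$ and $A\Omega$ have the same norm and the same mass spectrum.
For $\re w<0$, translate $A$ to the origin and use the same formula with $A$ and $B$ exchanged. This multiplies $\psi$ by $e^{-\fp\cdot(w,\xi)}$.
By \eqref{eq:Tpsi}, $f$ is analytic for $\re w\ne0$, and for a larger $N$,
\begin{equation}\label{eq:halfplanes}
|e^{k_*w}f(w,\xi)|\le C\mathsf a\|\psi\|(1+|\re w|^{-N})e^{-\varrho|\re w|}.
\end{equation}

\emph{Step 2: locality.}
We show that $f(\cdot,\xi)$ continues across the segment $\{iy\colon|y|<|\xi|\}$.
Take $l\le1$ with $|y|+l<|\xi|$, and consider the square with vertices $iy\pm l$ and $iy\pm il$.
By \eqref{eq:halfplanes}, the function
\[
\tilde f(w)=\big(l^2+(w-iy)^2\big)^Nf(w,\xi)
\]
is bounded on the sides of the square.
It suffices to show that inside the square $\tilde f$ equals its Cauchy integral over the sides.
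For large $N$ this identity can be differentiated in the positions.
So it also gives smoothness, and it is enough to prove it for local fields without derivatives, for which we use no assumption on the spectrum.

First replace $\psi$ by $\phi_c(z)\Omega$ with $z_0\le-T$, where $T$ is a large multiple of $1+|\xi|$.
By Lemma~\ref{lem:operator}, the formulas of Step 1 still define an analytic function on each half of the square.
Let $e$ be a unit tangent of the line through $0$ and $z$, and let $n$ be the unit normal pointing towards $(0,\xi)$.
Use $n$ as the time direction.
Since $|P|\le H$, the function $x\mapsto\avg{A(x)B(0)\phi_c(z)}$ is analytic in the convex tube
\[
\re x\cdot n>|\im x\cdot e|.
\]
As $|e_0|=|n_1|>0$, this tube contains $(iy,\xi)$ whenever $|y|<|\xi|$, whatever the slope of the line.
So the Cauchy identity holds for $\phi_c(z)\Omega$.
It is preserved by integration in $z$.
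By \eqref{eq:interp} and \eqref{eq:Tpsi}, applied to $e^{TH}\psi$, it passes to $\psi$.

\emph{Step 3: the maximum principle.}
If $|\xi|\le3$, then \eqref{eq:halfplanes} is enough. Otherwise let $d=|\xi|-2$.
Step 2 with $l=1$ and the maximum principle give $|f|\le C\mathsf a\|\psi\|$ for $|\re w|\le1$ and $|\im w|\le d$.
Consider
\[
e^{k_*w+\varrho\sqrt{w^2+d^2}}f(w,\xi)\qquad\text{on }\ \C\setminus\{|\re w|\le1,\ |\im w|\ge d\}.
\]
This function is bounded, since $\re\sqrt{w^2+d^2}\le|\re w|+d$.
On the boundary of the domain, $\re\sqrt{w^2+d^2}\le C\sqrt d$.
By the Phragm\'en--Lindel\"of principle, the function is at most $C\mathsf a\|\psi\|e^{C\sqrt d}$ everywhere.
For real $w$ this gives \eqref{eq:wavebound}.
\end{proof}

\subsection{The three-point coupling}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
By translation covariance we can write
\[
\avg{A(x)B(y)}_\psi=\int_I\psi(p)e^{-\fp\cdot y}W_{A,B}(x-y;p)\,dp ,
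\]
where $W_{A,B}$ takes values in $L^2(I)$.
If $A$ and $B$ are derivatives of $\phi$, it is a distribution on all of $\R^2$. In general it is defined away from the origin.
Under the Laplace transform $\widehat W(k)=\int e^{k\cdot x}W(x)dx$, the derivatives $\nabla_x$ and $\nabla_y$ become $-k$ and $-k'$, where $k'=\fp-k$.

Define
\[
j_a=(-\Delta+m_a^2)A_a,\qquad N_a=d_a(-\Delta)(O_a-q_a\partial^s\phi_a),
\]
and similarly for $b$.
By Propositions~\ref{prop:particles} and~\ref{prop:charge}, $j_a$ and $N_a$ create only states of mass at least $\mu_a=\bar\mu_{\sigma_a}-\delta$.
Lemma~\ref{lem:wave} therefore applies to the pairs $(j_a,j_b)$, $(N_a,j_b)$ and $(j_a,N_b)$.
Their Laplace transforms converge at infinity in the tube $|\re k-(k_*,0)|<\varrho$.

For $\delta=0$ and $\omega_+=\bar m_c$, the inequality in \eqref{eq:access} says exactly that the points $(\xi_a,\pm\ell)$ lie in this tube.
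Fix one sign, and let $k(p)$ be the nearby solution of
\begin{equation}\label{eq:shell}
k\cdot k=m_a^2,\qquad k'\cdot k'=m_b^2 .
\end{equation}
It is analytic in $p$, and real for $p=0$.
If $\delta$, $I$ and $\gamma$ are small, the tube contains a fixed polydisc around $(\xi_a,\pm\ell)$, and all $k(p)$ lie in the polydisc of half the radius.
An analytic function with values in $L^2(I)$ can be evaluated at $k=k(p)$ through its power series.
By Cauchy's estimates, the $L^2(I)$ norm of the result is bounded by a constant times the supremum over the polydisc.

\emph{Step 1: the Ward identity on shell.}
Take $n=3$ in \eqref{eq:ward}, with the field $c$ at a point $z$ in the distant past.
The identity holds for all such $z$.
By uniqueness of the Laplace transform, it holds separately on each part of the energy-momentum spectrum.
On the shell $m_c$ it reads
\[
\avg{O_a(x)\phi_b(y)}_\psi+\avg{\phi_a(x)O_b(y)}_\psi+q_c\avg{\phi_a(x)\phi_b(y)}_{(\fp_-/2)^s\psi}=0,
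\]
where $v_-=v_0-iv_1$ for a vector $v$.

Let $W=W_{A_a,A_b}$ and $\mathcal Q=q_a\partial_x^s+q_b\partial_y^s+q_c(\fp_-/2)^s$.
Let $U_1$ and $U_2$ be $W_{N_a,A_b}$ and $W_{A_a,N_b}$, multiplied by a smooth function which vanishes near $0$ and equals $1$ outside $B_1$.
Then $U_0=\mathcal QW+U_1+U_2$ has compact support.
Apply $K_a=-\Delta_x+m_a^2$ and $K_b=-\Delta_y+m_b^2$ to get
\[
\mathcal Q\,W_{j_a,j_b}=K_aK_bU_0-K_a(K_bU_1)-K_b(K_aU_2).
\]
Outside $B_1$ we have $K_bU_1=W_{N_a,j_b}$ and $K_aU_2=W_{j_a,N_b}$.
So these two functions, and $U_0$, have Laplace transforms in the tube.
By \eqref{eq:shell}, the transform of the right side vanishes at $k(p)$.
With $\mathsf g(p)=\widehat W_{j_a,j_b}(k(p);p)$, we conclude that
\begin{equation}\label{eq:product}
\big(q_a(-k_-(p))^s+q_b(-k'_-(p))^s+q_c\fp_-^s\big)\,\mathsf g(p)=0\qquad\text{for a.e. }p\in I .
\end{equation}

\emph{Step 2: the coupling does not vanish.}
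Let $R_a=m_a^2\phi_a-e_a\cdot V'$.
By \eqref{eq:taylor} and Proposition~\ref{prop:particles}, $\|R_a(f)\|_4\le C\gamma\|f\|_\infty$ for $f$ supported in a fixed bounded set.
Apply \eqref{eq:DS} twice, in the presence of a centred observable in the distant past.
The constant terms drop out, and in the limit we get
\[
\avg{K_a\phi_a(f)\,K_b\phi_b(g)}_\psi=-\avg{e_a\cdot V''(fg)e_b}_\psi+\avg{R_a(f)R_b(g)}_\psi .
\]
The last term is $O(\gamma^2)$.
By \eqref{eq:taylor}, $e_a\cdot V''e_b$ equals a constant plus $\gamma\sum_dC_{abd}\phi_{\bar d}+O(\gamma^2)$.
For $d\ne c$ we have $\avg{\phi_{\bar d}(fg)}_\psi=O(\gamma)$, by charge conservation or by \eqref{eq:KG}.
Hence, by \eqref{eq:wave},
\[
\gamma^{-1}W_{j_a,j_b}+C_{abc}\,z_c\,\omega^{-1/2}\,d_a(-\Delta_x)d_b(-\Delta_y)\,\delta_0\longrightarrow0\qquad(\gamma\to0)
\]
in the sense of distributions with values in $L^2(I)$.

By \eqref{eq:KG}, Lemma~\ref{lem:wave} applies to $(j_a,j_b)$ with $\mathsf a=C\gamma$.
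So the tails of $\gamma^{-1}W_{j_a,j_b}$ are bounded uniformly in $\gamma$, and the Laplace transforms converge uniformly on the polydisc. It follows that
\[
\gamma^{-1}\mathsf g+C_{abc}\,z_c\,\omega^{-1/2}\,d_a(-m_a^2)d_b(-m_b^2)\longrightarrow0\qquad\text{in }L^2(I).
\]
The second term is bounded away from zero.
Thus, for small $\gamma$, $\mathsf g$ is non-zero on a set of positive measure.

The first factor in \eqref{eq:product} is analytic in $p$, so it vanishes identically.
At $p=0$ this is \eqref{eq:boot} with $(\zeta_a,\zeta_b,\zeta_c)=(-k_-,-k'_-,m_c)$.
The two signs of $\ell$ give the two orientations of the triangle, and every other choice of the $\zeta$ differs from these by a common phase.
\end{proof}

\section{Proof of the main results}

Parts (i) and (ii) of Theorem~\ref{thm:main} are contained in Propositions~\ref{prop:measure} and~\ref{prop:particles}.
It remains to find enough accessible triples and to solve \eqref{eq:boot}.

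\begin{proof}[Proof of Theorem~\ref{thm:main}(iii) for $A_r$]
Since $m_a=m_{\bar a}$, we may assume $\sh\ge4$. Let $\theta=\pi/\sh$.

We first check that $(1,k,\overline{k+1})$ is accessible for $1\le k<\sh/2$.
The formula for $e_a$ shows that $C_{abc}\ne0$ whenever $a+b+c=0$ modulo $\sh$.
Two particles of mass $\bar m_1$ cannot have total charge $1$, so $\bar\mu_1=\bar m_1+\bar m_2$.
Subadditivity of $|\sin|$ and concavity of the sine on $[0,\pi]$ give $\bar\mu_k=\bar m_1+\bar m_{k-1}$ for $2\le k\le\sh/2$.
In units where $\bar m_k=\sin k\theta$,
\[
\xi_a=\sin\theta\cos k\theta,\qquad\xi_b=\sin k\theta\cos\theta,\qquad\ell=\sin\theta\sin k\theta .
\]
For $k=1$, the inequality in \eqref{eq:access} reads $\sin\theta<1+\cos\theta$, which is true. For $k\ge2$,
\[
\frac{(\bar\mu_1-\xi_a)(\bar\mu_k-\xi_b)}{\ell^2}=\frac{1+2\cos\theta-\cos k\theta}{1+\cos k\theta}>1 .
\]

Now consider the triangle with sides $m_1,m_k,m_{k+1}$.
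Let $A$ and $B$ be the angles opposite to $m_1$ and $m_k$. They are close to $\theta$ and $k\theta$, and so are acute.
As $q_{\overline{k+1}}=-q_{k+1}$, equation \eqref{eq:boot} reads
\[
q_1m_1^2e^{\pm2iB}+q_km_k^2e^{\mp2iA}=q_{k+1}m_{k+1}^2 .
\]
The three numbers $q_jm_j^2$ are therefore proportional to $\sin2A$, $\sin2B$ and $\sin2(A+B)$.
Put $y_j=q_jm_j$, so that $y_1\ne0$. Together with the law of sines we obtain
\begin{equation}\label{eq:sines}
\begin{aligned}
m_1:m_k:m_{k+1}&=\sin A:\sin B:\sin(A+B),\\
y_1:y_k:y_{k+1}&=\cos A:\cos B:\cos(A+B).
\end{aligned}
\end{equation}

For $k=1$ we have $A=B$. Call this angle $u$. It is close to $\theta$.
We claim that
\begin{equation}\label{eq:induct}
\frac{m_k}{m_1}=\frac{\sin ku}{\sin u},\qquad\frac{y_k}{y_1}=\frac{\cos ku}{\cos u},\qquad1\le k\le\lceil\sh/2\rceil .
\end{equation}
This holds for $k\le2$. Suppose that it holds for some $k$ with $2\le k<\sh/2$.
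By \eqref{eq:sines}, $(\sin A,\sin B)=\lambda(\sin u,\sin ku)$ and $(\cos A,\cos B)=\lambda'(\cos u,\cos ku)$ with $\lambda,\lambda'>0$. Hence
\[
\lambda^2\sin^2u+\lambda'^2\cos^2u=1=\lambda^2\sin^2ku+\lambda'^2\cos^2ku .
\]
Since $\sin^2u\ne\sin^2ku$, this forces $\lambda=\lambda'=1$.
Thus $A=u$ and $B=ku$, and \eqref{eq:sines} gives \eqref{eq:induct} for $k+1$.

If $\sh$ is even, then $q_{\sh/2}=-q_{\sh/2}=0$.
If $\sh$ is odd, then $m_{(\sh+1)/2}=m_{(\sh-1)/2}$.
In both cases \eqref{eq:induct} gives $\cos(\sh u/2)=0$.
So $u=\pi/\sh$, which proves \eqref{eq:A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii) for $E_8$]
The classical couplings $C_{112}$, $C_{122}$ and $C_{123}$ are non-zero \cite{BCDS,Dor}.
In units where $\bar m_1=1$ the threshold is $2$, and the following rounded values show that the three triples are accessible.
\[
\begin{array}{c|cccc}
(a,b,c)&\xi_a&\xi_b&\ell^2&(2-\xi_a)(2-\xi_b)\\\hline
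(1,1,2)&0.81&0.81&0.35&1.42\\
(1,2,2)&0.31&1.31&0.90&1.17\\
(1,2,3)&0.59&1.40&0.65&0.85
\end{array}
\]

Let $Q_a=q_am_a^7$ and $x=m_2/m_1$.
The polynomial $c(x)=x^7-7x^5+14x^3-7x$ satisfies $c(2\cos u)=2\cos7u$.
The first two triangles are isosceles, and \eqref{eq:boot} gives
\[
Q_2=c(x)Q_1,\qquad Q_1=c(1/x)Q_2 .
\]
Since $(Q_1,Q_2)\ne(0,0)$, both numbers are non-zero and $c(x)c(1/x)=1$.
This equation does not involve $\beta$ and has finitely many solutions.
As $x\to\bar m_2/\bar m_1$ when $\beta\to0$, we must have $x=\bar m_2/\bar m_1$ for all small $\beta$.

In the third triangle, let $A$ and $B$ be the angles opposite to $m_1$ and $m_2$.
Then $\sin B=x\sin A$, and the two orientations in \eqref{eq:boot} give $\sin7B=c(x)\sin7A$.
Write $\sin7A=\mathsf p(\sin A)$, where $\mathsf p(v)=7v-56v^3+112v^5-64v^7$.
Then $v=\sin A$ solves $\mathsf p(xv)=c(x)\mathsf p(v)$.
This equation does not involve $\beta$, and it is non-trivial because $x^7\ne x$.
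As before, $A$ equals its classical value for small $\beta$. The same then holds for $B$ and for $m_3/m_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Proposition~\ref{prop:particles}, the K\"all\'en--Lehmann measure of $\phi_a$ consists of an atom at $m_a$ and a part supported in $[\bar\mu_a-\delta,\infty)$.
The atom gives the Bessel function, and the remaining part is exponentially smaller.
Now apply \eqref{eq:A}.
\end{proof}

\appendix
\section{Removal of the regularisation}\label{app}

We complete the proof of Proposition~\ref{prop:measure}, using a dynamical coupling in the spirit of \cite{FS}. Here $\gamma$ is small and fixed.

\begin{lemma}\label{lem:couple}
Suppose that $\Lambda$ and $\Lambda'$ both contain $B_{2L}$.
There is a coupling of $\phi\sim\nu_{\eps,\Lambda}$ and $\phi'\sim\nu_{\eps,\Lambda'}$ such that $\phi-\phi'\to0$ in $L^2_{\mathrm{loc}}$ in probability as $\eps\to0$ and $L\to\infty$, uniformly in $\Lambda$ and $\Lambda'$.
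\end{lemma}

\begin{proof}
Sample the two fields outside $B_{2L}$ independently.
Inside, take a stationary law for the two Langevin dynamics driven by the same noise.
Such a law exists by time averaging, since the marginals are fixed.
The difference $w=\phi-\phi'$ evolves by $\dot w=\Delta w-V'(\phi)+V'(\phi')$.

Let $\eta=\min\big(1,2\log_+(L/|x|)/\log L\big)$.
Stationarity of $\E\int\eta^2|w|^2$ gives
\begin{equation}\label{eq:cacc}
\E\int\eta^2\Big(|\nabla w|^2+w\cdot\big(V'(\phi)-V'(\phi')\big)\Big)\le C\,\E\int|\nabla\eta|^2|w|^2 ,
\end{equation}
where on an edge $\eta^2$ and $|w|^2$ are averaged over the endpoints.
Both terms on the left are non-negative.

Cover the support of $\nabla\eta$ by dyadic squares of side $l$ comparable to $\max(\eps,c\min(1,L-|x|))$, with $c$ small.
On a square with $l>\eps$ we have $l|\nabla\eta|\le Cc\,\eta$.
By the Poincar\'e inequality on each square, the deviation of $w$ from its average can be absorbed into the left side of \eqref{eq:cacc}.
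The average has second moment at most $C_\gamma\log(2/l)$, by \eqref{eq:cond} and Lemma~\ref{lem:crude}.
Hence the left side of \eqref{eq:cacc} is at most
\[
C_\gamma\int|\nabla\eta|^2\log(2/l)\le C_\gamma/\log L .
\]

Put $f_i=\min(1,(\alpha_i\cdot w)^2)$.
We conclude that $\int|\nabla w|^2$ and $\int f_iM_i(\phi')$, taken over any fixed bounded set, tend to zero in probability.
On a unit square $Q$ with $\|M_i(\phi')-1\|_Q\le1/2$ for all $i$,
\[
\frac12\int_Qf_i\le\int_Qf_iM_i(\phi')+C\|\nabla w\|_{L^2(Q)} .
\]
By Lemmas~\ref{lem:crude} and~\ref{lem:local}, one of $n$ fixed and widely spaced squares has this property with probability at least $1-2^{-n}-o(1)$.
On that square $w$ tends to zero in measure.
Together with the gradient bound, this proves the lemma.
\end{proof}

For a fixed disc, the lattice free field and its chaos measures converge jointly in law as $\eps\to0$.
This is the standard convergence in the $L^2$ phase, see \cite{Sha}.
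As $0\le e^{-V}\le1$, the measures $\nu_{\eps,B_L}$ converge to the measure $\nu_L$ with density proportional to $e^{-V(B_L)}$ with respect to the Dirichlet free field.
By Lemma~\ref{lem:couple}, the finite dimensional distributions of $\nu_L$ are Cauchy as $L\to\infty$, and those of $\nu_{\eps,\Lambda}$ have the same limit.
By \eqref{eq:cond} and Minlos' theorem, the limit is a measure $\nu$ on distributions.
The discs give invariance under rotations and reflections.
The tori give translation invariance and reflection positivity.

It remains to identify the conditional law in $B_t$.
Let $\tilde\phi$ be obtained from $\phi$ by replacing the field in $B_t$ by $h+X$.
The formula for $\E[F\mid\cF_t]$ in Proposition~\ref{prop:measure} is equivalent to
\[
\E\big[F(\phi)e^{-V(B_t)(\tilde\phi)}\big]=\E\big[F(\tilde\phi)e^{-V(B_t)(\tilde\phi)}\big]
\]
for all bounded continuous cylinder functions $F$.
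This holds for $\nu_L$ by the Markov property of the free field.
The value $h(x)$ is $\phi$ tested against a harmonic measure, whose squared $H^{-1}$ norm is $O(\log(2/(t-|x|)))$.
By \eqref{eq:cond}, the variable $V(B_t)(\tilde\phi)$ and the linear functionals of $\tilde\phi$ are therefore $L^1$ limits of continuous cylinder functions of $(\phi,X)$, uniformly in $L$.
The identity thus passes to $\nu$.

\end{document}
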